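\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
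\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Tangency bounds on abelian schemes and the error term in Vojta's conjecture over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an abelian variety over the function field of a complex curve and let $D$ be a reduced divisor on $A$. Gao proved Vojta's conjecture for $(A,D)$: outside a proper closed subset, a section of height $h$ has at most $\eps h+O(1)$ non-transversal intersections with $D$. We prove that there are only $O(h^\eps)$ of them, apart from those forced by a coset on which $D$ is non-reduced. It follows that Vojta's inequality holds with error term $O(h^\eps)$, and with an exceptional set independent of $\eps$, whenever $A$ has no isogeny factor that is the square of an elliptic curve. In the presence of such a factor the linear error term is optimal. For a simple non-isotrivial family over $\overline\QQ$ of relative dimension at least two, the error term is bounded for all but $O(T^\eps)$ of the points of height at most $T$. As an application we obtain an asymptotic formula for the generalized integral points for which Phung and Dolce gave upper bounds.
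\end{abstract}
\tableofcontents

\section{Introduction}
We prove that a section of an abelian scheme over a complex curve is very rarely tangent to a given divisor. Once an explicit geometric source of tangencies is set aside, their number grows more slowly than every power of the height. This decides for which abelian varieties the error term in Vojta's conjecture can be made sublinear. We begin with the geometric statement and the idea of its proof, and then turn to Vojta's inequality and to generalized integral points.

\subsection{Tangencies of sections with a divisor}
Let $B$ be a smooth connected projective complex curve, put $K=\CC(B)$, and let $A$ be an abelian variety of dimension $n\ge1$ over $K$. Fix a proper flat model $f\colon\cA\to B$ and a dense Zariski open set $B^\circ\subseteq B$ over which it is an abelian scheme $\cA^\circ$. A point $P\in A(K)$ extends to a section $\sigma_P$. Let $T_A\subseteq A(K)$ be the group of points coming from the $K/\CC$-trace. By the Lang--N\'eron theorem $M=A(K)/T_A$ is finitely generated, say of rank $r$, and the canonical height $\widehat h$ of a symmetric ample line bundle is positive definite on $M\otimes\RR$ \cite{Conrad}. We put
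\[
H(P)=1+\widehat h(P).
\]

Let $Y\subsetneq A$ be a closed subscheme, with schematic closure $\cY\subset\cA$. For $P\in A(K)\setminus Y$, let $m_b(P,Y)$ be the length of $\sigma_P^{-1}(\cY)$ at $b\in B$, and set
\[
h_Y(P)=\sum_{b\in B}m_b(P,Y),\qquad N^{(1)}_Y(P)=\#\{b\in B:m_b(P,Y)>0\}.
\]
For a reduced divisor $D$, the function $h_D$ is a Weil height. We call $b$ a \emph{tangency} if $m_b(P,D)\ge2$; this includes passing through a singular point of $\cD$.

Some tangencies have an evident cause. Suppose that $A=E_1\times E_2$ is a product of elliptic curves and that $D$ is tangent to $E_1\times\{Q_2\}$ at $(Q_1,Q_2)$. Then the section $(P_1,Q_2)$ has a tangency wherever $P_1$ meets $Q_1$. The general form of this example is as follows.

\begin{defn}
Suppose that $m=m_b(P,Y)>0$. We say that $b$ is \emph{forced} if there are an abelian subvariety $A'\subseteq A_{\overline K}$ and a prime divisor $F$ of the coset $P+A'$ such that the scheme $Y\cap(P+A')$ contains $mF$, and $\sigma_P(b)$ lies in the closure of the image of $F$ in $\cA$.
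\end{defn}

\begin{mainthm}\label{thm:A}
For every closed subscheme $Y\subsetneq A$ and every $\eps>0$ there is a constant $C$ with the following property. For each $P\in A(K)\setminus Y$, all but at most $C\,H(P)^\eps$ of the points $b$ with $m_b(P,Y)>0$ are forced.
\end{mainthm}

No assumption is made on the trace of $A$ or on the singularities of $Y$. The individual multiplicities are uniformly bounded (Proposition~\ref{prop:mult}). So if $A$ is geometrically simple, the theorem gives
\[
h_D(P)-N^{(1)}_D(P)=O(H(P)^\eps),\qquad h_Y(P)=O(H(P)^\eps)
\]
for every reduced divisor $D$ and every $Y$ of codimension at least two, at \emph{all} rational points outside $D$, respectively $Y$. For a simple family that really varies, we can bound the tangencies of all sections together.

\begin{mainthm}\label{thm:B}
Suppose that $A$ is geometrically simple and not isotrivial, and let $D$ be a reduced divisor.
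\begin{enumerate}[\rm(i)]
\item There is a finite set $\Sigma\subset B$ such that, for every $\eps>0$,
\[
\#\{\sigma_P(b): P\in A(K)\setminus D,\ H(P)\le T,\ b\notin\Sigma,\ m_b(P,D)\ge2\}=O(T^\eps).
\]
\item Suppose also that $n\ge2$ and that $\cA^\circ\to B^\circ$ is defined over $\overline\QQ$. There is a constant $C$ such that, for every $\eps>0$, the inequality
\[
h_D(P)\le N^{(1)}_D(P)+C
\]
holds for all but $O(T^\eps)$ of the points $P\in A(K)\setminus D$ with $H(P)\le T$.
\end{enumerate}
\end{mainthm}
For comparison, $A(K)$ has about $T^{r/2}$ points with $H(P)\le T$.

The proofs start from the fact that, in Betti coordinates, $\sigma_P$ is a real surface of diameter $O(H(P)^{1/2})$. This is the lattice radius that appears in \cite{Dolce}. We record a tangency by the lattice vector that brings it back to the unit cube. These vectors lie in a fibre of one fixed definable family, so by the Pila--Wilkie theorem all but $O(H(P)^\eps)$ of the tangencies deform along a semialgebraic set. We lift the deformation to the universal vector extension of $\cA^\circ$, where tangency is an algebraic condition. The Ax--Schanuel theorem shows that the lift is Zariski dense in a divisor of the vector extension of an abelian subscheme. Such a divisor can only come from a multiple component of $D$ on a coset.

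This combination of point counting and functional transcendence is taken from the method of Pila and Zannier \cite{PZ}, in the form developed by Habegger and Pila \cite{HP}. Galois orbits play no role in Theorem~\ref{thm:A}. The use of the vector extension in questions of $abc$ type goes back to Buium \cite{Buium}.

\subsection{Vojta's conjecture and generalized integral points}
The functions $h_D$ and $N^{(1)}_D$ are defined in the same way on any projective variety over $K$. A change of model alters them by a bounded amount.

\begin{conj}[Vojta \cite{Vojta}, for rational points]\label{conj}
Let $X$ be a smooth projective variety over $K$, let $D$ be a normal crossings divisor, and let $L$ be a big line bundle. For every $\eps>0$ there is a proper closed subset $Z_\eps\subset X$ such that
\[
h_{K_X+D}(P)\le N^{(1)}_D(P)+\eps h_L(P)+O(1)\qquad(P\in X(K)\setminus Z_\eps).
\]
\end{conj}

For abelian varieties, linear bounds for $h_D$ in terms of $N^{(1)}_D$ were obtained by Buium when the trace vanishes \cite{Buium}, and by Buium and Noguchi--Winkelmann in the constant case \cite{Buium98,NW}. Dolce \cite{Dolce} proved such a bound for arbitrary trace when $D$ contains no coset of positive dimension. Gao \cite{Gao} then proved the conjecture for all abelian varieties, and proofs of the general conjecture have recently been announced \cite{Peng,OAIV}.

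Sublinear errors are known in special situations. Corvaja and Zannier \cite{CZ} obtained the exponent $2/3$ for the gcd of two units. Gcd bounds relative to a point of a constant abelian variety are given in \cite{Sing}. Bounded gcds relative to a point, along the multiples of a section, are the subject of \cite{GHT,BCT}. Finiteness theorems for tangencies are known when the divisor is the zero section of an elliptic surface \cite{CDMZ,UU}, and for tangencies of a curve with subgroup schemes \cite{Ottolini}.

Proofs of the Zilber--Pink conjecture have also been announced \cite{OAIZ}. That conjecture bears on the codimension two case of Theorem~\ref{thm:A}, where a bounded count is expected. In a non-constant family, however, tangency is a condition on the vector extension, which is not a mixed Shimura variety. None of these announcements is used below.

We next recall the notion introduced by Phung \cite{Phung}. Let $B_0\subseteq B$ be a nonempty open set with piecewise $C^1$ boundary, whose closure lies in $B^\circ$. Phung takes the complement of finitely many disks; we also allow, for instance, an arbitrarily small disk.

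\begin{defn}
The set of \emph{generalized integral points} of $(A,D)$ is
\[
I(s,B_0)=\{P\in A(K):\#\{b\in B_0:\sigma_P(b)\in\cD\}\le s\}.
\]
We denote its image in $M$ by $I(s,B_0)/T_A$.
\end{defn}

When $D_{\overline K}$ contains no coset of positive dimension, Phung bounded this image polynomially in $s$, and Dolce lowered the bound to $O((s+1)^{r/2})$ \cite[Theorem~B]{Dolce}.

\subsection{Applications to heights and counting}
The result to be improved is the following.

\begin{thm}[Gao {\cite[Theorems~1.1 and~1.3]{Gao}}]
Let $D\subset A$ be a reduced divisor, let $Y\subset A$ have codimension at least two, and let $\eps>0$. Outside a proper closed subset depending on $\eps$, both $h_D-N^{(1)}_D$ and $h_Y$ are at most $\eps H+O(1)$ on $A(K)$.
\end{thm}

Whether one can do better depends on a single condition.

\medskip\noindent\texttt{(E)} $A_{\overline K}$ has no isogeny factor of the form $E\times E$ with $E$ an elliptic curve.

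\begin{mainthm}\label{thm:C}
\begin{enumerate}[\rm(i)]
\item Assume \texttt{(E)}. Let $\pi\colon X\to A$ be a surjective generically finite morphism from a smooth projective variety, and let $D\subset X$ be a reduced divisor. There is a proper closed subset $Z\subset X$ such that, for every $\eps>0$,
\[
h_{K_X+D}(P)\le N^{(1)}_D(P)+O\bigl(H(\pi P)^\eps\bigr)\qquad(P\in X(K)\setminus Z).
\]
Likewise, if $Y\subset A$ has codimension at least two, then $h_Y=O(H^\eps)$ outside a proper closed subset independent of $\eps$.
\item Assume that \texttt{(E)} fails. After a finite extension of $K$, there is a normal crossings divisor $D\subset A$ with the following property. For every proper closed $Z\subset A$ there are $c>0$ and points $P\in A(K)\setminus Z$ of arbitrarily large height with $h_D(P)-N^{(1)}_D(P)\ge c\,H(P)$.
\end{enumerate}
\end{mainthm}

For the counting problem, let $\omega$ be the Betti form of $D$ (see \S\ref{sec:distribution}) and consider the partial canonical height of Xie and Yuan \cite{XY},
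\[
q(P)=\int_{B_0}\sigma_P^*\omega .
\]
For ample $D$ it is a positive definite quadratic form on $M\otimes\RR$. Let $v$ be the volume of $\{q\le1\}$, normalized so that $M/M_{\rm tors}$ has covolume one.

\begin{mainthm}\label{thm:D}
Let $D\subset A$ be a reduced ample divisor.
\begin{enumerate}[\rm(i)]
\item We have $H(P)=O(s+1)$ on $I(s,B_0)$.
\item Under \texttt{(E)}, there is a proper closed subset $Z\subset A$ such that
\[
\#\{b\in B_0:\sigma_P(b)\in\cD\}=q(P)+O(H(P)^{1/2})\qquad(P\in A(K)\setminus Z).
\]
\item Assume \texttt{(E)}, that $r\ge1$, and that $A(K)$ is Zariski dense. If $T_A=0$, or if $A$ is geometrically simple, then
\[
\#\bigl(I(s,B_0)/T_A\bigr)=\#M_{\rm tors}\cdot v\cdot s^{r/2}+O\bigl(s^{(r-1)/2}\bigr)\qquad(s\to\infty).
\]
\end{enumerate}
\end{mainthm}

Part (i) removes the hypothesis on cosets from the results of Phung and Dolce; compare \cite[Proposition~1.4]{Gao}. Gao obtains (ii) with error $o(H)$ along generic sequences \cite[\S1.3]{Gao}. Part (iii) shows that Dolce's exponent is exact and determines the leading constant.

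Our constants depend on the fixed family and are not made effective. We do not know whether $O(H^\eps)$ can be replaced by $O(1)$ for every point in Theorems~\ref{thm:A} and~\ref{thm:C}(i).

Theorems~\ref{thm:A} and~\ref{thm:B} are proved in \S\ref{sec:tangency}, and Theorems~\ref{thm:C} and~\ref{thm:D} in \S\ref{sec:applications}.

\section{Tangency estimates}\label{sec:tangency}

The bounds of this section may be proved after passing to a finite cover of $B$ and shrinking $B^\circ$. Indeed, heights are multiplied by a constant, and multiplicities are unchanged at unramified points and do not decrease at the others. Moreover, an unramified point lying below a forced point is forced. We therefore assume that:
\begin{itemize}
\item $B^\circ$ is affine and carries a nowhere vanishing vector field $\partial$;
\item $\cA^\circ$ is pulled back from a fine moduli space of polarized abelian varieties;
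\item the Zariski closure $G$ of the monodromy group of $\mathbb V=(R^1f_*\ZZ)^\vee|_{B^\circ}$ is connected.
\end{itemize}
The group $G$ is reductive by \cite[4.2.6]{HodgeII}. \emph{Definable} always refers to the o-minimal structure $\RR_{\rm an,exp}$, which has analytic cell decomposition \cite{vdDM}.

\subsection{Betti coordinates and the universal vector extension}\label{sec:betti}
Over a simply connected open set $U\subset B^\circ$, a basis of $\mathbb V$ gives holomorphic periods $\gamma_1,\dots,\gamma_{2n}$ and a real analytic map
\[
u\colon U\times\RR^{2n}\to\cA^\circ,\qquad u(b,x)=\exp_b\Bigl(\sum_jx_j\gamma_j(b)\Bigr).
\]
We call $x$ the \emph{Betti coordinates} of $u(b,x)$. One can cover $B^\circ$ by finitely many coordinate disks and sectors $U$ such that $u$ is definable on $U\times[-2,2]^{2n}$. This follows from the definability of the uniformization of the universal abelian variety \cite{PS}, since the period map on a sector is definable and lands in finitely many Siegel sets \cite{BKT}. From now on $U$ is one of these sets.

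Choose $P_1,\dots,P_r\in A(K)$ giving a basis of $M/M_{\rm tors}$, and continuous Betti coordinates $\beta_i\colon U\to\RR^{2n}$ of $\sigma_{P_i}$. The coordinates of $\sigma_{P_i}$ in $[0,1)^{2n}$ are definable, hence continuous on each of finitely many cells. On each cell they differ from $\beta_i$ by a constant. Thus $\beta_i$ is definable and \emph{bounded}. For $a\in\RR^r$ and $x\in\RR^{2n}$ put
\[
a\cdot\beta=\sum_ia_i\beta_i,\qquad \phi_{a,x}(b)=u(b,a\cdot\beta(b)+x).
\]
This is a holomorphic section over $U$, because $\sum_j\beta_{ij}\gamma_j$ is a holomorphic logarithm of $\sigma_{P_i}$. The map $(a,x,b)\mapsto\phi_{a,x}(b)$ is definable on the open set where $a\cdot\beta(b)+x\in(-2,2)^{2n}$.

Since $T_A$ is divisible, every $P\in A(K)$ is the sum of some $\sum a_iP_i$, a torsion point and a point of $T_A$. The last two have constant Betti coordinates. Hence
\begin{equation}\label{eq:coords}
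\sigma_P|_U=\phi_{a,x},\qquad a\in\ZZ^r,\quad |a|=O(H(P)^{1/2}),\quad x\in[0,1)^{2n}.
\end{equation}

Let $\pr\colon\cE\to\cA^\circ$ be the universal vector extension; we refer to \cite{MM} and \cite[\S6]{Bost} for the following facts. The bundle $\mathcal V=\Lie(\cE/B^\circ)$ is the de Rham homology of $\cA^\circ$, with its Gauss--Manin connection $\nabla$, and $\cE^{\rm an}=\mathcal V^{\rm an}/\mathbb V$. Our basis of $\mathbb V$ thus gives a covering map
\[
\Exp\colon U\times\CC^{2n}\to\cE|_U
\]
with group $\ZZ^{2n}$. We call $\lambda$ the \emph{flat coordinates} of $\Exp(b,\lambda)$. The Betti coordinates of $\pr\Exp(b,\lambda)$ are given by the real vector congruent to $\lambda$ modulo $\Fil^0\mathcal V_b$. The curves $\lambda=\text{const}$ are the integral curves of an \emph{algebraic} vector field $\xi$ on $\cE$ lifting $\partial$. Equivalently, $\Theta=d\lambda$ is an algebraic $\mathcal V$-valued one-form on $\cE$.

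An abelian subscheme $\cA'\subseteq\cA^\circ$ has rational homology $V'\subseteq V=\QQ^{2n}$. Its vector extension $\cE'$ is a closed subvariety of $\cE$ of dimension $\dim V'+1$, equal over $U$ to $\Exp(U\times V'_\CC)$.

Given $Y$ and $P\in A(K)\setminus Y$, let $J\subset\mathcal O_\cE$ be the ideal of the preimage of $\cY$ under the map $e\mapsto\sigma_P(b)+\pr(e)$, where $e$ lies over $b$. Let
\[
W_m(P,Y)\subset\cE
\]
be the Zariski closed set defined by $J,\xi J,\dots,\xi^{m-1}J$. If \eqref{eq:coords} holds and $\lambda$ is real, then
\begin{equation}\label{eq:W}
\Exp(b,\lambda)\in W_m(P,Y)\iff\phi_{a,x+\lambda}\text{ meets $\cY$ to order at least $m$ at }b.
\end{equation}
Since $P\notin Y$, the zero section of $\cE$ is not contained in $W_m(P,Y)$. We write $0_b$ for its point over $b$.

\begin{lem}\label{lem:divisor}
Let $\cA'$ be an abelian subscheme with generic fibre $A'$. Let $\cZ\subseteq W_m(P,Y)$ be a prime divisor of $\cE'$ that dominates $B^\circ$ and contains $0_b$. Then there is a prime divisor $F$ of $P+A'$ with $mF\subseteq Y\cap(P+A')$ whose closure contains $\sigma_P(b)$.
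\end{lem}
\begin{proof}
The ideal $J\mathcal O_{\cE'}$ is pulled back from a nonzero ideal on $\cA'$, and $\cE'\to\cA'$ is smooth with irreducible fibres. So $\cZ$ is the preimage of a prime divisor $\mathcal F\subset\cA'$. Let $F$ be the translate by $P$ of the generic fibre of $\mathcal F$. Its closure contains $\sigma_P(b)$, and the multiplicity $\mu$ of $Y\cap(P+A')$ along $F$ is the order of $J\mathcal O_{\cE'}$ along $\cZ$.

The field $\xi$ is tangent to $\cE'$. If it were tangent to $\cZ$, then $\cZ$ would contain the integral curve through $0_b$, which is the zero section. This is impossible. Hence, if $z$ is an equation of $\cZ$ at its generic point, $\xi z$ is a unit there, and so is $\xi^\mu(z^\mu)$. As $\cZ\subseteq W_m(P,Y)$, we get $\mu\ge m$.
\end{proof}

\subsection{Bounded multiplicities}
\begin{lem}\label{lem:valency}
Let $(g_p)$ be a definable family of holomorphic functions on open subsets of $\CC$. The number of isolated zeros of $g_p$, counted with multiplicity, is bounded independently of $p$. The total variation of $\arg g_p$ along a segment free of zeros is bounded independently of $p$ and the segment.
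\end{lem}
\begin{proof}
The fibres of a definable family have boundedly many connected components. An isolated zero of order $m$ splits into $m$ isolated points of $g_p^{-1}(t)$ for small $t\ne0$, which gives the first claim. The total variation is the integral over $\theta$ of the number of points of the segment where $g_p/|g_p|=e^{i\theta}$, which gives the second.
\end{proof}

The next statement is due to Buium \cite{Buium,Buium98} and Noguchi--Winkelmann \cite{NW} for divisors in the traceless and constant cases. Step~2 adapts the jet method of \cite{BV}.

\begin{prop}\label{prop:mult}
For every closed subscheme $Y\subsetneq A$ there is $m_0$ such that $m_b(P,Y)\le m_0$ for all $b\in B$ and all $P\in A(K)\setminus Y$.
\end{prop}
\begin{proof}
\textit{Step 1: Points of $B^\circ$.} Cover $\cA^\circ$ by finitely many affine open sets, and choose generators $g$ of the ideal of $\cY$ on each. Given $P$ and $b\in U$, change $x$ in \eqref{eq:coords} by an integer vector so that $a\cdot\beta(b)+x\in[0,1]^{2n}$. Near $b$, the functions $g\circ\sigma_P$ then belong to finitely many fixed definable families, and they do not all vanish identically. Lemma~\ref{lem:valency} applies.

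\step{Step 2: A fixed point $b\in B\setminus B^\circ$.} Let $R=\mathcal O_{B,b}$, with uniformizer $t$, and let $\mathcal N$ be the N\'eron model over $R$. We may compute $m_b$ with the closure of $Y$ in $\mathcal N$. Indeed, on the closure of the diagonal in $\mathcal N\times_B\cA$ the two ideals agree after inverting $t$, so the two multiplicities differ by a bounded amount.

The group $G_j=\mathcal N(R/t^{j+1})$ is a commutative complex algebraic group, and the kernel of $G_{j+1}\to G_j$ is a vector group. Let $\Gamma_j\subseteq G_j$ be the Zariski closure of the image of $A(K)=\mathcal N(R)$. We claim that $\dim\Gamma_j\le2n+r$.

Let $\Gamma$ be the identity component of $\Gamma_j$ and $\Gamma_u$ its unipotent part. The semiabelian variety $\Gamma/\Gamma_u$ has dimension at most $\dim G_0=n$, so $\operatorname{Ext}(\Gamma/\Gamma_u,\mathbb G_a)$ has dimension at most $n$. Therefore
\[
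\dim\Gamma_u\le n+\dim\Hom(\Gamma,\mathbb G_a).
\]
The image of $T_A$ in $\Gamma$ is an abelian variety, so every homomorphism $\Gamma\to\mathbb G_a$ kills it. Such a homomorphism is determined by its values on a subgroup of finite index of $A(K)$. Hence $\dim\Hom(\Gamma,\mathbb G_a)\le r$, and the claim follows.

The maps $\Gamma_{j+1}\to\Gamma_j$ are surjective with vector groups as kernels. They are therefore isomorphisms for $j\ge j_0$. The conditions $m_b>j$, for $j\ge j_0$, now define a decreasing sequence of Zariski closed subsets of the single variety $\Gamma_{j_0}$. It stabilizes at some $j_1$. If $m_b(P,Y)>j_1$, then $m_b(P,Y)=\infty$, that is, $P\in Y$.
\end{proof}

\subsection{Integer points and functional transcendence}
The following variant of \cite[Corollary~7.2]{HP} keeps track of the integer point from which a deformation starts.

\begin{lem}\label{lem:count}
Let $\Xi\subset\RR^l\times\RR^k\times\RR^d$ be definable, with finite fibres over $\RR^l\times\RR^k$, and let $\eps>0$. For $p\in\RR^l$ and $T\ge1$ there is a set $\Lambda\subset\RR^d$ of cardinality $O(T^\eps)$, uniformly in $p$, with the following property. Suppose that
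\[
(p,\nu_0,z_0)\in\Xi,\qquad \nu_0\in\ZZ^k,\qquad|\nu_0|\le T,\qquad z_0\notin\Lambda .
\]
Then there are a connected Nash submanifold $\cC\subset\RR^k$, with $\nu_0$ in its closure, and a non-constant real analytic map $\psi\colon\cC\to\RR^d$ with graph in $\Xi_p$, such that $\psi(\nu)\to z_0$ as $\nu\to\nu_0$.
\end{lem}
\begin{proof}
By analytic cell decomposition we may assume that $\Xi$ is the graph of an analytic map $\psi$ on a cell $\Xi'\subset\RR^l\times\RR^k$. By Pila's form of the Pila--Wilkie theorem \cite[Theorem~3.6]{Pila}, the integer points of $\Xi'_p$ of norm at most $T$ lie in $O(T^\eps)$ \emph{blocks} $\mathcal B\subseteq\Xi'_p$. These are fibres of finitely many definable families, and every point of a block $\mathcal B$ has a neighbourhood in $\mathcal B$ that is semialgebraic of dimension $\dim\mathcal B$.

For each block, only finitely many $z$ satisfy $\dim(\psi^{-1}(z)\cap\mathcal B)=\dim\mathcal B$. Their number is bounded by uniform finiteness. Let $\Lambda$ consist of these values $z$ for all the blocks.

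If $\nu_0\in\mathcal B$ and $\psi(\nu_0)\notin\Lambda$, then $\psi$ is constant on no neighbourhood of $\nu_0$ in $\mathcal B$. Decompose a semialgebraic neighbourhood into finitely many connected Nash submanifolds. Those whose closure contains $\nu_0$ still cover a neighbourhood of $\nu_0$. By continuity, $\psi$ is non-constant on one of them.
\end{proof}

We use two results on an admissible graded-polarizable variation $\mathbb L$ of integral mixed Hodge structures over a smooth connected variety $S$. Let $\Pi$ be the Zariski closure of its monodromy group.

\begin{itemize}
\item \emph{Normality} \cite[Theorem~1]{Andre}. At a very general point of $S$, the identity component of $\Pi$ is a normal subgroup of the Mumford--Tate group.
\item \emph{Ax--Schanuel} \cite[Theorem~1.3]{BT}, see also \cite{BCFN}. Give $\mathbb L\otimes\mathcal O$ its algebraic structure with regular singularities. In its frame bundle, the Zariski closure $\Omega$ of a flat leaf is a $\Pi$-torsor over $S$. If a $w$-dimensional analytic germ in the leaf has Zariski dense image in $S$, then its Zariski closure in $\Omega$ has dimension at least $w+\dim\Pi$.
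\end{itemize}

In the next proposition, the matrix $\rho$ will be the identity for Theorem~\ref{thm:A}. It is allowed to vary for Theorem~\ref{thm:B}.

\begin{prop}\label{prop:AS}
Let $\cC$ be a connected Nash manifold, and let
\[
\psi\colon\cC\to U,\qquad\lambda\colon\cC\to\CC^{2n},\qquad\rho\colon\cC\to\Mat=\Mat_{k\times2n}(\CC)
\]
be real analytic. Assume that $\psi$ is non-constant and that $(\rho,\rho\lambda)$ is a real-valued Nash immersion. Put $e=\Exp(\psi,\lambda)$, and let $\cZ\subseteq\cE\times\Mat$ be the Zariski closure of the image of $(e,\rho)$. Then there is an abelian subscheme $\cA'\subseteq\cA^\circ$, with rational homology $V'$, such that:
\begin{enumerate}[\rm(i)]
\item the Betti coordinates of $\pr(e)$ are constant on $\cC$ modulo $V'_\RR$;
\item for each $\rho_0\in\Mat$, every component of the fibre $\cZ_{\rho_0}$ has dimension at least $\rk(\rho_0|_{V'_\CC})$.
\end{enumerate}
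\end{prop}
\begin{proof}
Since $\cC$ is connected, $\cZ$ is irreducible, and every nonempty open subset of $\cC$ has Zariski dense image in it. Let $S$ be the smooth locus of $\cZ$. It dominates $B^\circ$.

\step{Step 1: The variation of mixed Hodge structures.} On $\mathcal L=\mathcal V_S\oplus\mathcal O_S$ consider the algebraic flat connection
\[
(v,c)\mapsto(\nabla v-c\,\Theta,\ dc).
\]
It is an extension of connections with regular singularities, so it has regular singularities \cite[II.4.6]{Deligne}. Its flat sections are spanned by $\mathbb V\oplus0$ and by $(\log e,1)$, where $\log e$ is a local logarithm in $\mathcal V$ of the tautological point of $\cE$. These sections generate an integral local system $\mathbb L$.

Put $W_{-1}=\mathbb V$ and $\Fil^0\mathcal L=\Fil^0\mathcal V_S\oplus\mathcal O_S$. Reducing the first component modulo $\Fil^0\mathcal V$ identifies $\mathbb L$ with the Hodge realization of the one-motive $[\ZZ\to\cA^\circ_S]$, $1\mapsto\pr(e)$. Thus $\mathbb L$ is admissible and graded-polarizable \cite[\S4]{Andre}.

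\step{Step 2: The abelian subscheme.} The image of $\pi_1(S)$ has finite index in $\pi_1(B^\circ)$, and $G$ is connected. So there is an exact sequence
\[
0\to V'\to\Pi\to G\to1,\qquad V'\subseteq\Hom(\QQ,V)=V,
\]
and the subspace $V'$ is stable under $G$. By normality it is also stable under the generic Mumford--Tate group. It is therefore a subvariation of Hodge structures of $\mathbb V_\QQ$ over $B^\circ$, and it defines $\cA'$.

The monodromy of $\mathbb L_\QQ/V'$ factors through the reductive group $G$. Hence its invariant part surjects onto the weight zero quotient $\QQ$. By the theorem of the fixed part \cite{SZ,Andre}, the invariant part is a constant mixed Hodge substructure. It therefore contains a flat real section of $\Fil^0$ lying over $1$.

In each fibre of $\mathbb L_\RR/V'_\RR$ there is exactly one element of $\Fil^0$ over $1$. It is $(\log e-x,1)$, where $x$ denotes the Betti coordinates of $\pr(e)$. Its flatness means that $x$ is locally constant on $S$ modulo $V'_\RR$. This proves (i) on an open subset of $\cC$, and hence everywhere by analyticity.

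\step{Step 3: The dimension count.} Put $w=\dim\cC$. Near a point mapping to $S$, complexify $(e,\rho)$ to a holomorphic map from a $w$-dimensional polydisk to $S$. It is an immersion, because its composite with the local holomorphic map $(\rho,\rho\lambda)$ is one. Its image is Zariski dense. Lift it to the flat leaf, and let $\mathcal W\subseteq\Omega$ be the Zariski closure of the lift. By Ax--Schanuel,
\begin{equation}\label{eq:lower}
\dim\mathcal W\ge w+\dim\Pi .
\end{equation}

In the flat basis of Step~1, the algebraic section $(0,1)$ of $\mathcal L$ has coordinates $(-\lambda,1)$. So $\lambda$ extends from the leaf to a regular map $\Omega\to\CC^{2n}$, on which $V'_\CC\subseteq\Pi(\CC)$ acts by translations. Let $\kappa$ be the maximal rank of $\rho|_{V'_\CC}$ on $\cZ$. Over a general point of $S$, every level set of $\rho\lambda$ in the fibre of $\Omega$ then has dimension at most $\dim\Pi-\kappa$. Consequently
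\begin{equation}\label{eq:upper}
\dim\mathcal W\le\trdeg\CC(e,\rho,\rho\lambda)+\dim\Pi-\kappa,
\end{equation}
where $\CC(e,\rho,\rho\lambda)$ is the field generated by the coordinates of these functions on $\cC$.

As $(\rho,\rho\lambda)$ is a Nash map, $\trdeg\CC(\rho,\rho\lambda)\le w$. If $\delta$ is the dimension of the general fibre of $\cZ$ over its image in $\Mat$, it follows that $\trdeg\CC(e,\rho,\rho\lambda)\le w+\delta$. Comparing \eqref{eq:lower} and \eqref{eq:upper} gives $\delta\ge\kappa$. Every component of every fibre has dimension at least $\delta$, which proves (ii).
\end{proof}

\subsection{Tangencies of one section}
\paragraph{Proof of Theorem~\ref{thm:A}.}
By Proposition~\ref{prop:mult}, it suffices to fix $m\ge1$ and one of the sets $U$, and to consider the points $b\in U$ with $m_b(P,Y)=m$.

\step{Step 1: The definable family.} Consider the tuples $((a,x),\lambda,b)\in\RR^{r+2n}\times\RR^{2n}\times U$ such that
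\begin{equation}\label{eq:family}
a\cdot\beta(b)+x+\lambda\in[0,1]^{2n},\qquad\phi_{a,x+\lambda}\text{ meets $\cY$ to order at least $m$ at }b.
\end{equation}
They form a definable set, since derivatives of definable functions are definable. Let $\Xi$ be the subset where $b$ is isolated among the solutions with the same $(a,x,\lambda)$. It is definable and has finite fibres.

Let $P\notin Y$, with $(a,x)$ as in \eqref{eq:coords}. If $m_{b_0}(P,Y)=m$, choose $\lambda_0\in\ZZ^{2n}$ satisfying the first condition of \eqref{eq:family} at $b_0$. Then $\phi_{a,x+\lambda_0}=\sigma_P|_U$ meets $\cY$ in a finite set, so $((a,x),\lambda_0,b_0)\in\Xi$. Since the $\beta_i$ are bounded, $|\lambda_0|=O(H(P)^{1/2})$.

Lemma~\ref{lem:count} now gives a set $\Lambda$ of $O(H(P)^\eps)$ points. We show that $b_0$ is forced if $b_0\notin\Lambda$.

\step{Step 2: Lifting the deformation.} Let $\cC\subset\RR^{2n}$ and $\psi\colon\cC\to U$ be given by the lemma. Let $\cZ\subseteq\cE$ be the Zariski closure of the image of
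\[
\lambda\mapsto\Exp(\psi(\lambda),\lambda).
\]
By \eqref{eq:W}, $\cZ\subseteq W_m(P,Y)$. It dominates $B^\circ$ because $\psi$ is non-constant. Letting $\lambda\to\lambda_0$ shows that it contains $\Exp(b_0,\lambda_0)=0_{b_0}$.

\step{Step 3: The forcing divisor.} Apply Proposition~\ref{prop:AS} with $\rho$ the identity. As $\lambda$ is real, it is itself the vector of Betti coordinates. By (i) and continuity, $\cC\subseteq\lambda_0+V'_\RR$. Since $\lambda_0$ is integral, this gives $\cZ\subseteq\cE'$. By (ii),
\[
\dim\cZ\ge\dim V'=\dim\cE'-1 .
\]
But $\cZ\ne\cE'$, because $W_m(P,Y)$ does not contain the zero section. Thus $\cZ$ is a prime divisor of $\cE'$, and Lemma~\ref{lem:divisor} shows that $b_0$ is forced.\qed

\subsection{Tangencies of all sections}
\paragraph{Proof of Theorem~\ref{thm:B}.}
Here the trace vanishes over every finite extension of $K$, so $A(K)$ is finitely generated. We repeat the preceding argument, but now treat $a$ as part of the integer point.

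\step{Step 1: Removing fibres that contain cosets.} Consider the pairs $(y,[v])$ in $\cD\times_{B^\circ}\mathbb P(\Lie\cA^\circ)$ with $y+\exp(\CC v)\subseteq\cD$. They are defined by the vanishing at $y$ of all derivatives along $v$ of a local equation of $\cD$. So they form a Zariski closed set, which is proper over $B^\circ$. Its image misses every $b$ with $\cA_b$ simple, in particular a very general $b$, and is therefore finite.

After shrinking $B^\circ$, we may thus assume that no fibre $\cD_b$ contains a coset of positive dimension. Put $\Sigma=B\setminus B^\circ$.

\step{Step 2: Counting.} In \eqref{eq:coords}, $x$ takes only finitely many values. Fix one of them, and fix $U$. Take $Y=D$ and $m=2$ in the definition of $\Xi$, and adjoin the coordinate $z=a\cdot\beta(b)+x+\lambda$. Apply Lemma~\ref{lem:count} with integer variable $(a,\lambda)$ and output $(b,z)$. For $H(P)\le T$ the relevant integer points have norm $O(T^{1/2})$, so we obtain a set $\Lambda$ of $O(T^\eps)$ pairs $(b,z)$. As $\sigma_P(b)=u(b,z)$, part (i) follows if every tangency gives a pair in $\Lambda$.

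Suppose that a tangency $b_0$ of some $P\notin D$ does not, and let $(a_0,\lambda_0)$ be its integer point. We get a connected Nash manifold $\cC\subset\RR^r\times\RR^{2n}$ and a non-constant analytic map $(\psi,z)$ on it.

If $\psi$ is constant, then $z$ is a non-constant Nash map with $u(b_0,z)\in\cD_{b_0}$. By the Ax--Lindemann theorem \cite[Theorem~2.1]{PZ}, a subvariety of an abelian variety that contains the exponential of a semialgebraic arc contains a coset of positive dimension. This contradicts Step~1. So $\psi$ is non-constant.

\step{Step 3: Lifting the deformation.} Since $B^\circ$ is affine, $\sigma_{P_i}$ lifts to an algebraic section $\widetilde P_i$ of $\cE$. Choose flat coordinates $\ell_i\colon U\to\CC^{2n}$ of $\widetilde P_i$ congruent to $\beta_i$ modulo $\Fil^0$. The section $\partial\ell_i=\Theta(d\widetilde P_i(\partial))$ of $\mathcal V$ is algebraic, so it defines an algebraic vertical vector field $\eta_i$ on $\cE$. For $c\in\CC^r$, the integral curves of $\xi_c=\xi+\sum c_i\eta_i$ are
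\[
b\mapsto\Exp(b,c\cdot\ell(b)+\text{const}).
\]
Let $J$ be the ideal attached to $(P,D)$ in \S\ref{sec:betti}, and let $W\subset\cE\times\CC^r$ be the Zariski closed set defined by $J$ and $\xi_cJ$. Its fibre over $c=0$ is $W_2(P,D)$.

On $\cC$ define
\[
c=a-a_0,\qquad\mu=c\cdot\ell(\psi)+\lambda-\lambda_0,\qquad e=\Exp(\psi,\mu).
\]
The integral curve of $\xi_c$ through $e$, projected to $\cA^\circ$ and translated by $\sigma_P$, is $\phi_{a,x+\lambda}$. Hence $(e,c)\in W$. Moreover $(e,c)\to(0_{b_0},0)$ as $(a,\lambda)\to(a_0,\lambda_0)$.

\step{Step 4: The contradiction.} Apply Proposition~\ref{prop:AS} to the fibre power $(\cA^\circ)^{r+1}$, with flat coordinates $(\mu,\ell_1(\psi),\dots,\ell_r(\psi))$ and with
\[
\rho(v_0,\dots,v_r)=v_0-\sum_ic_iv_i .
\]
The value of $\rho$ on these coordinates is $\lambda-\lambda_0$, so the hypotheses hold. The variety $\cZ$ of the proposition is identified with a subvariety of $W$ containing $(0_{b_0},0)$. At $c=0$ the map $\rho$ is the first projection. As $A$ is geometrically simple, it sends $V'$ either to $0$ or onto $V$.

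In the first case, the Betti coordinates of $\pr(e)$ are constant by (i), and they are zero by passing to the limit. Then $\sigma_P(\psi)\in\cD$ on $\cC$. Since $\psi$ is non-constant, this contradicts $P\notin D$.

In the second case, (ii) shows that $W_2(P,D)$ contains a prime divisor of $\cE$ through $0_{b_0}$. This divisor dominates $B^\circ$, because $\cD$ contains no fibre. By Lemma~\ref{lem:divisor}, $D$ has a multiple component, which is again a contradiction. This proves (i).

\step{Step 5: From points to sections.} Under the hypotheses of (ii), we claim that $P\mapsto\sigma_P(b)$ is injective on $A(K)$ for all but finitely many $b$. We may assume that all endomorphisms of $A$ are defined over $K$. Since the trace vanishes, all sections are defined over $\overline\QQ$. Let $Q_1,\dots,Q_k\in A(K)$ be a maximal family independent over $\operatorname{End}(A)$. The curve they trace in $(\cA^\circ)^k$ lies in no proper subgroup scheme, even after base change. By \cite[Theorem~1.1]{BC}, such a curve has only finitely many points lying on flat subgroup schemes of codimension at least two.

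A nonzero section that vanishes at some $b\in B^\circ$ is not torsion. So it has a multiple $\sum\varphi_jQ_j$ with $(\varphi_j)\ne0$, and the kernel of $(\varphi_j)$ is a flat subgroup scheme of codimension $n\ge2$. This proves the claim.

Enlarge $\Sigma$ accordingly. By (i), only $O(T^\eps)$ points $P$ with $H(P)\le T$ have a tangency outside $\Sigma$. All the others satisfy $h_D(P)-N^{(1)}_D(P)\le m_0\,\#\Sigma$ by Proposition~\ref{prop:mult}.\qed

\section{Bounding heights and generalized integral points}\label{sec:applications}

\subsection{The exceptional set}
We use the following theorem of Kirby \cite[Theorem~4.6]{Kirby}. Let $A$ be an abelian variety over an algebraically closed field of characteristic zero, and fix a degree bound. Then there is a finite set of proper abelian subvarieties with this property. If $Y'\subseteq A$ is an irreducible subvariety of bounded degree, $A'$ is an abelian subvariety, and $F$ is a component of $Y'\cap A'$ with
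\[
\dim F>\dim Y'+\dim A'-\dim A,
\]
then $F$ lies in a coset of a member of the finite set.

\begin{lem}\label{lem:finite}
Work over $\overline K$ and assume \texttt{(E)}. For each $d$ there is a finite set $\mathcal S$ of abelian subvarieties of $A$ with the following property. Let $D$ be an effective divisor of degree at most $d$ with $0\notin D$. If $D|_{A'}$ is non-reduced for some abelian subvariety $A'$, then $D|_{A''}$ is non-reduced for some $A''\in\mathcal S$.
\end{lem}
\begin{proof}
We use induction on $\dim A$. By \texttt{(E)}, $A$ has only finitely many elliptic subgroups. We put these and $A$ itself in $\mathcal S$. In particular we may assume that $D$ is reduced.

Suppose that $D|_{A'}\ge2F$ with $F$ prime. An effective divisor disjoint from an abelian subvariety is invariant under it. Since $A'$ is the sum of its simple subvarieties, one of them meets $F$, and $D$ is non-reduced on it. We may therefore assume that $A'$ is simple, and of dimension at least two.

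Fix $0\ne v\in\Lie A'$. Let $Y_v\subseteq D$ be defined locally by $g=\partial_vg=0$, where $g$ is an equation of $D$. It contains $F$, and its components have bounded degree. Let $Y'$ be a component containing $F$.

If $Y'$ were a component of $D$, then $v$ would lie in the Lie algebra of its stabilizer. By simplicity the stabilizer would contain $A'$. Then $A'=F+A'\subseteq D$, contrary to $0\notin D$. So $Y'$ has codimension at least two.

Thus $F$ is a component of $Y'\cap A'$ to which Kirby's theorem applies. It lies in a coset of some $A_1\subsetneq A$ from a fixed finite set. As $\dim F>0$ and $A'$ is simple, $A'\subseteq A_1$. We conclude by applying the induction hypothesis to $D|_{A_1}$, which has bounded degree.
\end{proof}

\begin{prop}\label{prop:Z}
Assume \texttt{(E)} and let $D\subset A$ be a reduced divisor. There is a proper closed subset $Z\supseteq D$ such that, for every $\eps>0$,
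\[
\#\{b\in B:m_b(P,D)\ge2\}=O(H(P)^\eps)\qquad(P\in A(K)\setminus Z).
\]
If $A$ is geometrically simple, one can take $Z=D$.
\end{prop}
\begin{proof}
If $P$ has a forced tangency, then $(D-P)|_{A'}$ is non-reduced for some $A'$. This cannot happen when $A$ is geometrically simple. In general, Lemma~\ref{lem:finite} applied to the translates of $D$ lets us take $A'$ in a fixed finite set.

For each such $A'$, the generic fibre of $D_{\overline K}\to A_{\overline K}/A'$ is reduced, hence geometrically reduced. So the non-reduced fibres lie over a proper closed subset of $A_{\overline K}/A'$. Let $Z$ be the union of $D$, the preimages of these subsets, and their conjugates over $K$. Points outside $Z$ have no forced tangency, and Theorem~\ref{thm:A} applies.
\end{proof}

\subsection{Improved error term}
\paragraph{Proof of Theorem~\ref{thm:C}(i).}
Let $R$ be the ramification divisor of $\pi$, so that $K_X\sim R$. Choose a reduced divisor $\Delta\subset A$ that contains $\pi(D\cup R)$ and is singular along the image of every contracted component of $R$. For some $c>0$ we then have
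\[
D\le\pi^*\Delta,\qquad2R_{\rm red}\le\pi^*\Delta,\qquad R+D\le c\,\pi^*\Delta .
\]
The corresponding inequalities between multiplicities hold exactly outside a fixed finite subset of $B$, and up to a constant on that subset.

Let $P\in X(K)$ with $\pi P\notin\Delta$. At a point $b$ outside the finite subset with $m_b(\pi P,\Delta)\le1$, we get $m_b(P,R)=0$ and $m_b(P,D)\le1$. At every other point, $m_b(P,R)+m_b(P,D)$ is bounded by Proposition~\ref{prop:mult}. Summing over $b$ gives
\[
h_{K_X+D}(P)\le N^{(1)}_D(P)+O\bigl(1+\#\{b:m_b(\pi P,\Delta)\ge2\}\bigr).
\]
Now apply Proposition~\ref{prop:Z} to $\Delta$.

For the assertion on $Y$, take $\Delta=\Delta_1+\Delta_2$ reduced, with both $\Delta_i$ containing the support of $Y$. Every $b\in B^\circ$ with $m_b(P,Y)>0$ is then a tangency for $\Delta$. Propositions~\ref{prop:mult} and~\ref{prop:Z} finish the proof.\qed

\paragraph{Proof of Theorem~\ref{thm:C}(ii).}
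After extending $K$, there are homomorphisms $\varphi\colon A\to E^2$ and $\iota\colon E^2\to A$ with $\varphi\iota=[k]$ for some $k\ge1$. Let $A_1$ be the identity component of $\ker\varphi$. We may also assume that $A_1(K)$ is Zariski dense in $A_1$, and that $E(K)$ contains a point $Q$ of positive canonical height. Put
\[
D=\varphi^{-1}(\{0\}\times E+E\times\{0\}).
\]

The curves $\{R+\iota(jy,y):y\in E\}$, for $j\ge1$ and $R\in A_1(K)$, have Zariski dense union. Given $Z$, choose one that is not contained in $Z\cup D$. For large $N$, the point $P_N=R+\iota(jNQ,NQ)$ lies outside $Z\cup D$, and $H(P_N)\asymp N^2$.

Since $\varphi(P_N)=(jkNQ,kNQ)$, we have $m_b(P_N,D)\ge2m_b(kNQ,\{0\})$ outside a fixed finite set of points $b$. By Proposition~\ref{prop:mult} that finite set contributes a bounded amount. Hence
\[
h_D(P_N)-N^{(1)}_D(P_N)\ge h_{\{0\}}(kNQ)-O(1)\asymp N^2.\qed
\]

\subsection{Distribution of the intersection points}\label{sec:distribution}
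We return to the original open set $B^\circ$. Only compact subsets of it occur here, and over these the definability statements of \S\ref{sec:betti} are immediate.

The \emph{Betti form} of $D$ is the closed two-form $\omega$ on $\cA^\circ$ whose pull-back under $u$ is the constant alternating form on $\RR^{2n}$ representing $c_1(\cD_b)$. By \eqref{eq:coords}, $q$ is a quadratic form in $a$.

We recall why $q$ is positive definite for ample $D$; see \cite{XY}. For real $a$, the form $\sum_j\gamma_j\,d(a\cdot\beta)_j$ has type $(1,0)$. By the Riemann relations, $\phi_{a,0}^*\omega\ge0$, with equality only where $d(a\cdot\beta)=0$. If $q(a)=0$, then the $\mathbb V_\RR$-valued form $d(a\cdot\beta)$ vanishes on $B_0$, hence on $B^\circ$ by analyticity. Up to sign, its class is the image of $a$ under the Parshin map $M\otimes\RR\to H^1(B^\circ,\mathbb V_\RR)$. This map is injective \cite[\S3.3]{Dolce}, so $a=0$.

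\begin{prop}\label{prop:distribution}
For $P\in A(K)\setminus D$,
\[
\sum_{b\in B_0}m_b(P,D)=q(P)+O(H(P)^{1/2}).
\]
\end{prop}
\begin{proof}
Put $N=H(P)^{1/2}$ and $m_b=m_b(P,D)$. By a partition of unity, it suffices to prove
\begin{equation}\label{eq:local}
\sum_{b\in B_0}\theta(b)m_b=\int_{B_0}\theta\,\sigma_P^*\omega+O(N)
\end{equation}
for a fixed smooth function $\theta$ with compact support in a small coordinate disk $U\Subset B^\circ$. By \eqref{eq:coords}, $|d\sigma_P|=O(N)$ on $U$. Fix a smooth hermitian metric on $\mathcal O(\cD)$ over $B^\circ$, with Chern form $c_1$. Let $\mathbf s$ be the canonical section, and put $\Phi=\log\|\mathbf s\circ\sigma_P\|^2$.

\step{Step 1: A bound on small squares.} Cover the support of $\theta$ by a grid of squares $\mathcal Q$ of side $\delta/N$, with $\delta>0$ small and fixed. Then $\sigma_P$ maps each square into one of finitely many fixed relatively compact semialgebraic charts, on which $\cD$ has an algebraic equation $g$. After changing $x$ by an integer vector, $a\cdot\beta+x$ stays in $(-2,2)^{2n}$ on $\mathcal Q$. So Lemma~\ref{lem:valency} applies to $g\circ\sigma_P$ on $\mathcal Q$, uniformly in $P$ and $\mathcal Q$.

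For a holomorphic function, $\log|\cdot|$ and $\arg$ have gradients of equal length. Integrate the bound for the variation of the argument over the horizontal and the vertical segments of $\mathcal Q$. The metric adds $O(N)$ to the gradient of $\Phi$. We obtain
\begin{equation}\label{eq:square}
\sum_{b\in\mathcal Q}m_b=O(1),\qquad\int_{\mathcal Q}|\nabla\Phi|=O(1/N).
\end{equation}

\step{Step 2: Poincar\'e--Lelong.} Choose a smooth $\chi\colon U\to[0,1]$ with $|\nabla\chi|=O(N)$ that equals the indicator function of $B_0$ outside the $1/N$-neighbourhood of $\partial B_0$. This neighbourhood meets $O(N)$ squares, and on them $|\nabla(\theta\chi)|=O(N)$. On the remaining $O(N^2)$ squares, $|\nabla(\theta\chi)|=O(1)$. By \eqref{eq:square},
\[
\sum_b\theta(b)\chi(b)m_b-\int\theta\chi\,\sigma_P^*c_1=-\int d(\theta\chi)\wedge d^c\Phi=O(N).
\]

\step{Step 3: Removing the auxiliary choices.} Over a slightly larger disk, $\cA$ retracts onto a fibre, so $c_1-\omega=d\alpha$ for a fixed smooth one-form $\alpha$. Since $\int|\nabla(\theta\chi)|=O(1)$,
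\[
\int\theta\chi\,\sigma_P^*(c_1-\omega)=-\int d(\theta\chi)\wedge\sigma_P^*\alpha=O(N).
\]
Finally, replacing $\chi$ by the indicator function of $B_0$ affects $O(N)$ squares. Each contributes $O(1)$ to the sum and to the integral. This proves \eqref{eq:local}.
\end{proof}

\subsection{Counting in the Mordell--Weil lattice}
\paragraph{Proof of Theorem~\ref{thm:D}.}
A point of $I(s,B_0)$ does not lie in $D$. By Propositions~\ref{prop:mult} and~\ref{prop:distribution}, it satisfies
\[
q(P)\le m_0s+O(H(P)^{1/2}).
\]
Since $q$ is positive definite, $1+q\asymp H$, and (i) follows.

For (ii), take $Z$ from Proposition~\ref{prop:Z}. Outside $Z$, discarding multiplicities changes the sum in Proposition~\ref{prop:distribution} by $O(H(P)^\eps)$. Taking $\eps=1/2$ gives the assertion.

For (iii), parts (i) and (ii) provide a constant $C$ such that, for large $s$ and $P\notin Z$,
\begin{equation}\label{eq:sandwich}
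q(P)\le s-C\sqrt s\ \Longrightarrow\ P\in I(s,B_0)\ \Longrightarrow\ q(P)\le s+C\sqrt s .
\end{equation}
The number of elements of $M$ with $q\le t$ is $\#M_{\rm tors}\cdot v\,t^{r/2}+O(t^{(r-1)/2})$. For $t=s\pm C\sqrt s$ this is the formula we want, so it remains to account for the points of $Z$.

Suppose first that $T_A=0$. By the Mordell--Lang theorem \cite{Faltings}, $Z\cap A(K)$ is a finite union of cosets of subgroups of $A(K)$. None of these subgroups has finite index, since $A(K)$ is Zariski dense. So $Z$ contains $O(s^{(r-1)/2})$ points of height $O(s)$. By (i), these are the only points of $Z$ that can affect the count.

Suppose finally that $A$ is geometrically simple and $T_A\ne0$. Then $Z=D$, which is disjoint from $I(s,B_0)$. Moreover $T_A$ is Zariski dense in $A$, so every element of $M$ has a representative outside $D$. Thus \eqref{eq:sandwich} applies to all classes, and the formula follows.\qed

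\end{document}
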